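# The limit distribution of the bivariate isotonic least squares estimator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the pointwise rate and limit law of the isotonic least squares estimator with two continuous covariates. At a smooth point where both partial derivatives are positive, the error has exact order $n^{-1/4}(\log n)^{-1/8}$. The limit is the height of an elastic line in white noise. The energy of this line requires renormalisation, and we prove that the renormalised energy exists and is unique.

## 1. Introduction

Let $Y_i=f(\mathbf X_i)+\varepsilon_i$ for $1\le i\le n$, where $f:[0,1]^2\to\mathbb R$ is nondecreasing in each coordinate. The least squares estimator (LSE) $\hat f_n$ is any minimiser of $\sum_i(Y_i-h(\mathbf X_i))^2$ over such functions $h$.

**Previous results.** With one covariate, the LSE has rate $n^{-1/3}$ and a Chernoff limit [3]. Anevski and Pastukhov [1] found the limit law on a fixed countable pre-ordered set, such as a fixed grid. With two continuous covariates, the global squared risk is known to be at most $n^{-1/2}$ times a power of $\log n$ [4, 12, 13].

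The best pointwise theory is that of Han and Zhang [14]. It concerns a different estimator, the max–min block estimator, which has rate $n^{-1/4}$ in our setting. They considered a limit theory for the LSE hard to expect, because the class of lower sets is too large. (An earlier approach through multivariate convex minorants was proposed in [2]. We neither use nor assess it.)

**The new result.** We assume the following.

- The $\mathbf X_i$ are i.i.d. with a bounded density $\pi$.
- The $\varepsilon_i$ are i.i.d. and independent of the design, with mean $0$, variance $\sigma^2>0$, and $E e^{c|\varepsilon_1|}<\infty$ for some $c>0$.
- At an interior point $\mathbf x_0$ we have $\pi(\mathbf x_0)>0$ and, for some $\alpha\in(0,1]$ and $a_1,a_2>0$,
$$f(\mathbf x)=f(\mathbf x_0)+(a_1,a_2)\cdot(\mathbf x-\mathbf x_0)+O(|\mathbf x-\mathbf x_0|^{1+\alpha}),\qquad \pi(\mathbf x)=\pi(\mathbf x_0)+O(|\mathbf x-\mathbf x_0|^{\alpha}).$$

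**Theorem 1.** *There are a universal constant $\kappa\in(0,\infty)$ and a random variable $Z$ with a universal law such that*
$$\Big(\frac{n\,\pi(\mathbf x_0)}{2\sigma^2a_1a_2}\Big)^{1/4}\Big(\frac{\kappa}{3}\log n\Big)^{1/8}\big(\hat f_n(\mathbf x_0)-f(\mathbf x_0)\big)\xrightarrow{d}Z .$$
*The law of $Z$ is symmetric and has an almost everywhere positive density.*

The variable $Z$ is defined in Section 6. The constant $\kappa$ is the constant $a^*$ of Otto and Palmieri [16], recalled in Section 5.4.

Thus the LSE converges strictly faster than the block estimator at every such point. This does not contradict the local minimax bound $n^{-1/4}$ of [14], because $f$ is fixed here. We make no claim about lattice designs or about three or more covariates.

**Method.** The idea of [1] is to localise the fit near a level set of $f$, centre and rescale by equivariance, and then apply a fixed map to the limiting noise. Our argument for a level curve has a similar outline. The new difficulty is that the variational problem for the limiting noise has infinite value, so the limiting map must be constructed.

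Closely related problems are studied in [5, 6, 16, 17]. Those papers obtain tightness and asymptotics of optimal values, and [16] raises the question of renormalisation. Theorem 2 constructs the renormalised object from a Poisson cutoff. Our scaling and the use of concentration in a bootstrap follow [17]. The uniqueness proof adapts the strategy of Gwynne–Miller [11] and Ding–Gwynne [9] for Liouville quantum gravity metrics. Section 6 uses the shift identity of [8], and the word "landscape" comes from [7].

**Notation.** Constants $c,C$ may change from line to line. For a random variable, put $\|Y\|=\inf\{a:Ee^{|Y|/a}\le2\}$. We often use the following union bound: if $\|Y_k\|\le1$ for all $k\ge1$, then $\|\sup_k|Y_k|/\log(1+k)\|\le C$.

## 2. Landscapes

### 2.1 The continuum object

A *pair* consists of points $p=(s,x)$ and $q=(t,y)$ with times $s<t$. For a pair put
$$\Delta=t-s,\qquad w=1+|x|+|y|,\qquad Q=\frac{(y-x)^2}{2\Delta}.$$
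A *path* is a continuous function $\gamma:[s,t]\to\mathbb R$. For a signed measure $\nu$ put
$$\nu[\gamma]=\int_{(s,t]\times\mathbb R}\big(1\{y\le\gamma(u)\}-1\{y\le0\}\big)\,\nu(du,dy).$$
We use the same notation for a density $g$. For a white noise $W$ we write $W[pq]$ when $\gamma$ is the segment from $p$ to $q$, and take a continuous version.

A *landscape* is a continuous function $L$ on pairs with three properties.

- It is superadditive: $L(p,q')\ge L(p,q)+L(q,q')$.
- Every pair is joined by a *geodesic*, meaning a path with $A(\gamma)=L(p,q)$. Here the *action* $A(\gamma)$ is the infimum, over partitions of $[s,t]$, of the sum of $L$ over consecutive points of $\gamma$.
- On each bounded time interval there is a finite $\Lambda\ge 1$ such that all pairs with $\Delta\le1/2$ satisfy
$$|L+Q|\le\Lambda\,\Delta^{1/4}w.\tag{1}$$

The action is additive under concatenation and upper semicontinuous. Let $\Lambda(L)$ be the least $\Lambda\ge1$ for which (1) holds for all pairs with times in $[0,1]$.

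Consider the following axioms for a white noise $W$ on $\mathbb R^2$ and a random landscape $L$.

**(L1)** The restrictions of $(W,L)$ to disjoint time intervals are independent.

**(L2)** For every map $\varphi(t,y)=(t+t_0,\,y+y_0+vt)$, we have $(W\circ\varphi,L^\varphi)\overset d=(W,L)$, where
$$L^\varphi(p,q)=L(\varphi p,\varphi q)+v(y-x)+\tfrac12v^2\Delta-W[\varphi(s,0)\varphi(t,0)].$$
Equivalently, the joint law of $W$ and the field $L+Q-W[pq]$ is invariant under $\varphi$.

**(L3)** For $0<\delta\le1$, the number $c_\delta=\delta^{-1}EL((0,0),(\delta,0))$ is finite, and $c_1=0$. The landscapes $L^{(\delta)}(p,q)=\delta^{-1}L(\delta p,\delta q)-c_\delta\Delta$ satisfy $\sup_\delta\|\Lambda(L^{(\delta)})\|<\infty$.

**(L4)** For $g\in C_c(\mathbb R^2)$, let $L^g(p,q)$ be the supremum of $A(\gamma)+g[\gamma]$ over paths from $p$ to $q$. Then the law of $(W+g,L^g)$ has density $\exp(W(g)-\frac12\int g^2)$ with respect to that of $(W,L)$.

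### 2.2 The Poisson model

Let $\Pi=\sum_i\xi_i\delta_{z_i}$, where $(z_i)$ is a unit-rate Poisson process in the plane. The marks $\xi_i$ are i.i.d. with mean $0$, variance $1$ and $\|\xi_1\|<\infty$. Put
$$T_s=\max\{\Pi[\gamma]:\gamma\text{ is 1-Lipschitz from }(0,0)\text{ to }(s,0)\},\qquad G(s)=ET_s .$$
The function $G$ is continuous, nonnegative and superadditive. After a rotation by $45^\circ$, it is the expected maximum of the total mark over the lower sets of a square of area $s^2/2$.

We use the up-right matching theorem [15, 18, 19]: for $k\ge2$ independent uniform points in a square with independent fair signs, the expected maximal signed sum over lower sets is of order $\sqrt k(\log k)^{3/4}$. It gives
$$G(s)\asymp s(\log s)^{3/4}\qquad(s\ge2).\tag{2}$$
To pass from signs to general marks, note that $G$ is unchanged by $\xi\mapsto-\xi$, by complementation and reflection. Hence symmetrising the marks changes $G$ by a factor between 1 and 2. For symmetric marks, Jensen's inequality gives the lower bound. The upper bound follows by writing $|\xi|=\int_0^\infty1\{|\xi|>u\}\,du$, since $\int_0^\infty P(|\xi|>u)^{1/2}du<\infty$.

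We also need concentration. Let $M$ be the maximum of $\sum_i\xi_ih(z_i)$ over a class of functions $|h|\le1$, all supported in a set containing on average at most $v$ points, where $v\ge1$. Then
$$P(|M-EM|>u)\le2\exp\{-c\min(u^2/v,\,u)\}.\tag{3}$$
To see this, split the set into $\lceil v\rceil$ parts, each with at most one expected point, and reveal them in turn. The martingale differences are conditionally subexponential, so Bernstein's inequality applies.

Adding independently marked points increases an expected maximum, by Jensen's inequality. So suppose a Poisson process in a square is dominated by a homogeneous one with $v\ge2$ expected points. Then (2) and (3) give
$$\Big\|\max_{S\text{ lower}}\Big|\sum_{z_i\in S}\xi_i\Big|\Big\|\le C\sqrt v\log v.\tag{4}$$

For large $\ell$ put
$$\tau=\tau(\ell)=G(\ell)/\ell,\qquad\beta=\tau^{-2/3}\asymp(\log\ell)^{-1/2},\qquad\omega=\ell\tau^{-1/3}.$$
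Write $z_i=(\ell t_i,\beta\ell y_i)$. The points $(t_i,y_i)$ have intensity $\omega^2$. Call a path or a pair *admissible* if its slopes are at most $1/\beta$ in absolute value. Define
$$W_\ell=\omega^{-1}\sum_i\xi_i\delta_{(t_i,y_i)},\qquad A_\ell(\gamma)=W_\ell[\gamma]-\beta^{-2}\Delta,\qquad L_\ell(p,q)=\max_\gamma A_\ell(\gamma),$$
where the maximum is over admissible paths from $p$ to $q$. Maximisers are again called geodesics.

**Theorem 2.** *Exactly one law of $(W,L)$ satisfies (L1)–(L4), and under it $L$ is a function of $W$. For every mark distribution as above, $(W_\ell,L_\ell)\xrightarrow{d}(W,L)$, in finite-dimensional distributions for $W_\ell$ and locally uniformly for $L_\ell$. Moreover, for a universal $\kappa\in(0,\infty)$,*
$$\tau(\ell)\sim\big(\tfrac43\kappa\log\ell\big)^{3/4}.\tag{5}$$

## 3. A uniform bound

For an admissible pair put
$$r=\sqrt{\Delta^2-\beta^2(y-x)^2},\qquad Q_\ell=\beta^{-2}(\Delta-r)=\frac{(y-x)^2}{\Delta+r}\in[Q,2Q].$$
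Lorentz boosts preserve area and the class of 1-Lipschitz graphs. In the coordinates of the square, they are the maps $(x_1,x_2)\mapsto(\lambda x_1,x_2/\lambda)$. Therefore
$$F:=L_\ell+Q_\ell=W_\ell[pq]+\omega^{-1}(T-ET)+m(r),\qquad m(r)=\frac{G(r\ell)-rG(\ell)}{\omega},\tag{6}$$
where $T$ has the law of $T_{r\ell}$.

Write $\langle\Delta\rangle=\max(\Delta,\omega^{-2})$. Let $\Lambda_\ell\ge1$ be the least constant such that, for times in $[0,1]$:

- $F\le\Lambda_\ell\langle\Delta\rangle^{1/4}w$ for all admissible pairs;
- $F\ge-\Lambda_\ell\langle\Delta\rangle^{1/4}w$ for all pairs with $\beta|y-x|\le\Delta/2$.

**Proposition 3.** *The norm $\|\Lambda_\ell\|$ is bounded as $\ell\to\infty$.*

*Proof.* Put $\bar\omega(s)=1+s(\log(2+s))^{-1/4}$. Let $K(S)\ge1$ be the least constant such that, for $0\le s'\le s\le S$,
$$\|T_s-G(s)\|\le K(S)\bar\omega(s),\qquad G(s)-G(s')-G(s-s')\le K(S)\bar\omega(s).$$
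By (2) and (3), $K(S)\le C\log(2+S)$. Fix a large $\ell$ and write $K=K(2\ell)$. We bound $\Lambda_\ell$ linearly in $K$, and then improve both defining inequalities to bounds that are sublinear in $K$.

*Step 1: fixed pairs.* For $r\le2$ we have $\bar\omega(r\ell)\le C\omega\langle r\rangle^{1/2}$. Hence
$$|m(a+b)-m(a)-m(b)|\le CK\langle a+b\rangle^{1/2}\qquad(a+b\le2).$$
Let $M=\sup_{r\le1}|m(r)|\langle r\rangle^{-1/2}$. For $r\le1/2$, comparison with $m(2r)$ gives $|m(r)|\le(M/\sqrt2+CK)\langle r\rangle^{1/2}$. Since $m(1)=0$, comparison with $m(1-r)$ gives the same bound for $1/2\le r\le1$. So $M\le CK$. Comparison with $m(r-1)$ extends the estimate to $r\le2$. By (3) and (6),
$$|m(r)|\le CK\langle r\rangle^{1/2},\qquad\|F(p,q)\|\le CK(\langle\Delta\rangle w)^{1/2}\qquad(r,\Delta\le2).\tag{7}$$

*Step 2: all pairs.* Fix a small $\varepsilon>0$. We always have
$$|F|\le\beta^{-2}\Delta+|W_\ell|\big((s,t]\times[-w-\Delta/\beta,\,w+\Delta/\beta]\big).$$
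Cut the plane into rectangles of duration $\omega^{-2}$ and height 1. Their $|W_\ell|$-masses are independent and have norm at most $C/\omega$. By Chernoff's inequality and a union bound, the part $|y|\le2w$ of every column over $[0,1]$ has mass at most $Yw$, where $\|Y\|\le C\omega^{-1}\log\omega$. It follows that $\|\Lambda_\ell\|<\infty$, and that pairs with $\Delta\le\omega^{-2}/\varepsilon$ contribute at most $C_\varepsilon$ to this norm.

Now take any other pair, with $2^{-j-1}<\Delta\le2^{-j}$ and $2^k\le w<2^{k+1}$. Put $\eta=\varepsilon2^{-6(j+k)}$. Choose $p^-,p^+\in(\eta\mathbb Z)^2$ before and after $p$, at time distance in $[\eta,2\eta]$ and height distance at most $\eta$. Choose $q^\pm$ likewise. Superadditivity gives
$$L_\ell(p,q)\le L_\ell(p^-,q^+)-L_\ell(p^-,p)-L_\ell(q,q^+).$$
If $\beta|y-x|\le\Delta/2$, then $(p^+,q^-)$ is admissible, and
$$L_\ell(p,q)\ge L_\ell(p^+,q^-)+L_\ell(p,p^+)+L_\ell(q^-,q).$$

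Let $\Lambda^*$ be the maximum of $\Lambda_\ell$ and its two time translates by $\pm1/2$. On each of the four short pairs, $L_\ell\ge-\eta-C\varepsilon^{1/4}\Lambda^*\Delta^{1/4}w$. Passing from $(p,q)$ to either grid pair changes $r$ by at most $C\sqrt\eta$. It therefore changes $Q_\ell$ by at most $Cw^2\Delta^{-2}\sqrt\eta\le C\Delta$.

The class $(j,k)$ uses at most $C_\varepsilon2^{C(j+k)}$ grid pairs. By (7), the maximum of $|F|/(\Delta^{1/4}w)$ over them has norm at most $C_\varepsilon K(1+j+k)2^{-j/4-k/2}$. Summing over the classes gives
$$\|\Lambda_\ell\|\le C_\varepsilon K+C\varepsilon^{1/4}\|\Lambda_\ell\|.$$
For small $\varepsilon$ we conclude that
$$\|\Lambda_\ell\|\le CK.\tag{8}$$

*Step 3: improved fluctuations.* Suppose a geodesic from $(0,0)$ to $(t,0)$, with $t\le1$, reaches height $y$. Splitting it there gives $-\Lambda_\ell\le-2y^2+2\Lambda_\ell(1+|y|)$. Hence $|y|\le3\Lambda_\ell$.

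Let $M=T_\ell/\omega$, and let $M_b$ be the same maximum over paths with $|\gamma|\le b$. For $u\ge C\sqrt K$ take $b=u\sqrt K$. Apply (8) to the event $M\ne M_b$, and apply (3) with $v=2b\omega^2$ to $\omega M_b$. This gives
$$P(|M-EM_b|>u)\le4e^{-cu/\sqrt K}<\tfrac12 .$$
Thus $EM_b$ is within $u$ of a median of $M$, and so $\|M-EM\|\le C\sqrt K$. The same argument applies at smaller scales, and bounded scales are trivial. Hence
$$\|T_s-G(s)\|\le C\sqrt K\,\bar\omega(s)\qquad(s\le\ell).\tag{9}$$

*Step 4: improved additivity.* Put $\eta=K^{-8}/12$. Then $\eta\ge\omega^{-2}$, because $K\le C\log\ell$. Let $a,b>0$ with $a+b\le3/4$. A geodesic from $o=(0,0)$ to $o'=(a+b,0)$ passes through a point $(a,y)$ with $|y|\le3\Lambda_\ell$. Take $y'\in\eta\mathbb Z$ within $\eta$ of $y$. As in Step 2,
$$L_\ell(o,o')\le L_\ell(o,(a+\eta,y'))+L_\ell((a-\eta,y'),o')+C\eta^{1/4}(\Lambda^*)^2 .$$
The last term has mean at most $C$.

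For fixed $y'$, the first two terms have means at most $m(a+\eta)$ and $m(b+\eta)$, because $G$ is nondecreasing. By (6) and (9), their centred versions have norm at most $C(\sqrt K+\sqrt{|y'|})$. So, simultaneously for all admissible $y'\in\eta\mathbb Z$, the centred versions are at most
$$Y\big(\sqrt K+\sqrt{|y'|}\big)\log(2+|y'|/\eta),\qquad\text{where }\|Y\|\le C.$$
Insert $|y'|\le4\Lambda_\ell$ and take expectations. This gives
$$m(a+b)\le m(a+\eta)+m(b+\eta)+CK^{3/4}.\tag{10}$$

By (7), $|m|\le C$ on $[0,3\eta]$. Applying (10) to $(a-\eta,2\eta)$ shows that $m(a+\eta)\le m(a)+CK^{3/4}$ for $\eta<a\le1/2$. For $a\le\eta$ this is immediate. Hence
$$m(a+b)-m(a)-m(b)\le CK^{3/4}\qquad(a+b=1/2).$$

Together with (9), applied for all large $\ell$, this proves $K(S)\le CK(4S)^{3/4}$. Iterating and using $K(S)\le C\log(2+S)$ shows that $K(S)$ is bounded. Now apply (8). ∎

## 4. Existence

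The next two lemmas are deterministic. In Lemma 4, $L$ is a landscape or $L_\ell$, and endpoints lie in a fixed bounded set. The number $\Lambda$ is a constant for (1), or for the inequalities defining $\Lambda_\ell$, valid for $\Delta\le1/2$ on the time interval concerned.

**Lemma 4.**

(a) *If $A(\gamma)\ge-M(1+\sup|\gamma|)$ with $M\ge0$, then $|\gamma(t)-\gamma(s)|\le C(M+\Lambda)|t-s|^{1/2}$.*

(b) *On compact sets of pairs, $L$ has a bound and a modulus of continuity depending only on $\Lambda$. For $L_\ell$ this holds up to an error tending to $0$ as $\ell\to\infty$.*

(c) *If $L$ is a landscape and $g\in C_c(\mathbb R^2)$, then $L^g$ is a landscape with action $A+g[\cdot]$.*

*Proof.* (a) Put $H=\sup|\gamma|$. Along any partition with mesh at most $1/2$ and boundedly many points, $\sum Q\le C(M+\Lambda)(1+H)$. Include a maximum point of $|\gamma|$ in the partition. Cauchy–Schwarz then gives $H\le C(M+\Lambda)$. Including $s$ and $t$ instead gives the claim.

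(b) Splitting the segment $pq$ into short pieces shows that $L(p,q)\ge-C\Lambda$. So geodesics are bounded by (a), and $L$ is bounded above as well. Let $p',q'$ be within $\eta\le\delta/2$ of $p,q$. Replace the first and last pieces of duration $\delta$ of a geodesic by geodesics from $p'$ and to $q'$. This gives
$$L(p',q')\ge L(p,q)-C_\Lambda(\delta^{1/4}+\eta\delta^{-2}).$$
For $L_\ell$ there is an extra term $o(1)$, since $Q_\ell\to Q$.

(c) Maximisers exist by (a) and semicontinuity, and $|L^g-L|\le C\Delta$. So $L^g$ is continuous by the proof of (b), and it is a landscape. Its action $A^g$ is clearly at least $A+g[\cdot]$.

Conversely, let $A^g(\gamma)>-\infty$. Join the points of finer and finer partitions of $\gamma$ by maximisers. The resulting paths satisfy $A+g[\cdot]\ge A^g(\gamma)$, and they converge to $\gamma$ by (a). Upper semicontinuity finishes the proof. ∎

**Lemma 5.** *Suppose that, along a sequence, $L_\ell\to L$ locally uniformly and the constants $\Lambda$ stay bounded on each bounded time interval. Then $L$ is a landscape.*

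*Let $p_\ell\to p$ and $q_\ell\to q$ with fixed times. Let $\nu_\ell$ be signed measures with $\nu_\ell^\pm\to g^\pm$ vaguely, where $g$ is continuous. Assume that $\nu_\ell[\gamma]\le C$ for all admissible paths from $p_\ell$ to $q_\ell$. Then*
$$\max(A_\ell+\nu_\ell[\cdot])\to\max(A+g[\cdot]).$$
*Paths that maximise up to $o(1)$ are precompact, and their limit points maximise $A+g[\cdot]$.*

*Proof.* If $\gamma_\ell\to\gamma$ uniformly, then $\nu_\ell[\gamma_\ell]\to g[\gamma]$. Also $\limsup A_\ell(\gamma_\ell)\le A(\gamma)$, as one sees by using a fixed partition.

Conversely, let $A(\gamma)>-\infty$. Join the points of a partition of $\gamma$ by $L_\ell$-geodesics, starting at $p_\ell$ and ending at $q_\ell$. The actions converge to a number at least $A(\gamma)$. By Lemma 4(a), refining the partition slowly gives paths $\gamma_\ell\to\gamma$ with $\liminf A_\ell(\gamma_\ell)\ge A(\gamma)$.

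Near-maximisers have $A_\ell\ge-C$, by comparison with an $L_\ell$-geodesic. So they are precompact by Lemma 4(a). These three facts prove the convergence statements. The case $\nu_\ell=0$ supplies geodesics for $L$. Continuity follows from Lemma 4(b), and the other properties pass to the limit. ∎

By Proposition 3 and Skorokhod's representation theorem, every sequence $\ell\to\infty$ has a subsequence that can be realised with the following properties.

- The translates of $\Lambda_\ell$ by half-integer times converge almost surely.
- $L_\ell$ converges almost surely at rational pairs. By Lemmas 4(b) and 5, it then converges locally uniformly to a landscape $L$.
- $W_\ell(g)\to W(g)$ in probability for each $g\in L^2$, where $W$ is a white noise. This uses the central limit theorem and the identity $EW_\ell(g)^2=\int g^2$.

We check the axioms. Axiom (L1) is inherited from the Poisson process.

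*(L2).* The joint law of $W_\ell$ and $F-W_\ell[pq]$ is invariant under translations and boosts. In our coordinates the boost with rapidity $\beta v$ is
$$(t,y)\mapsto\big(t\cosh\beta v+\beta y\sinh\beta v,\ \ y\cosh\beta v+t\beta^{-1}\sinh\beta v\big).$$
It converges to the shear $(t,y)\mapsto(t,y+vt)$.

*(L3).* Proposition 3 gives uniform integrability, so $m(\delta)\to\delta c_\delta$ and $c_1=0$. Since
$$m(\delta)=\delta\beta^{-2}\big(\tau(\delta\ell)/\tau(\ell)-1\big),\tag{11}$$
we have $\tau(\delta\ell)/\tau(\ell)\to1$. Let $\beta',\omega'$ be the parameters at scale $\delta\ell$, and put $\phi(t,y)=(\delta t,\delta y\beta'/\beta)$. Then
$$L_{\delta\ell}(p,q)=\frac{\omega}{\omega'}\big(L_\ell(\phi p,\phi q)-m(\delta)\Delta\big)\longrightarrow L^{(\delta)}(p,q).$$
Now apply Proposition 3 at scale $\delta\ell$ and Fatou's lemma.

*(L4).* Multiply the intensity of the marked process by $e^{g(t,y)\xi/\omega}$. The likelihood ratio is
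$$\exp\Big(W_\ell(g)-\omega^2\int E(e^{g\xi/\omega}-1)\Big).$$
It is bounded in $L^2$ and converges to $\exp(W(g)-\frac12\int g^2)$.

The tilted process can also be obtained from the original one by adding points with $g\xi>0$ and deleting points with $g\xi<0$. This replaces $W_\ell$ by $W_\ell+\nu_\ell$, where every atom of $\nu_\ell$ has the sign of $g$. The mean density of $\nu_\ell$ is $\omega E[\xi(e^{g\xi/\omega}-1)]$, which tends to $g$. Its integrals against bounded functions have variance $O(1/\omega)$. So $\nu_\ell^\pm\to g^\pm$ in probability. Lemma 5 identifies the limit of the tilted model as $(W+g,L^g)$, which proves (L4).

## 5. Uniqueness

Let two laws satisfy the axioms. Couple $L$ and $L'$ to the same $W$, conditionally independently given $W$.

The triple $(W,L,L')$ satisfies (L1), because each conditional law factorises over disjoint time intervals. It also satisfies (L2) and (L4). Indeed, the transformations in those axioms are invertible on $W$, they act separately on $L$ and $L'$ given $W$, and the density depends only on $W$.

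Put $D=L-L'$. Then $D$ is subadditive along $L$-geodesics and superadditive along $L'$-geodesics. We show that $D=0$.

### 5.1 Sums along geodesics

Fix $\lambda\in\{1,\frac12,\frac14,\dots\}$. In this section a geodesic without stated endpoints runs from $(0,0)$ to $(\lambda,0)$. Let $N$ range over powers of 2, and put $\delta=\lambda/N$.

A *cell* $I=(i,k,k')$, with $1\le i\le N$ and $k,k'\in\mathbb Z$, is the segment from $((i-1)\delta,k\delta)$ to $(i\delta,k'\delta)$. The *view* from $I$ is obtained as follows: move $I$ to the time axis by (L2), rescale by $\delta$ as in (L3), and restrict the triple to times in $[0,1]$.

For a given $N$ all views have the same law, and views with distinct $i$ are independent. Passing to a view preserves geodesics, and the correction terms in (L2) cancel in $D$. Let $\Lambda_I$ be the larger of the two constants $\Lambda(\cdot)$ of the view.

A path $\gamma$ determines integers $k_i=\lfloor\gamma(i\delta)/\delta\rfloor$ and cells $I_i=(i,k_{i-1},k_i)$. In the view from $I_i$, the path starts and ends at heights in $[0,1]$.

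**Lemma 6.** *There is a constant $C_0$, independent of $\lambda$, with the following property. For each $N$, let $U_I\ge0$ be a fixed function of the view from $I$, with $Ee^{U_I}\le2$. Then almost surely, for all large $N$, every geodesic of $L$ or $L'$ satisfies $\sum_iU_{I_i}\le C_0N$.*

*Proof.* For any probability $\mu$ on integer sequences $\mathbf k=(k_0,\dots,k_N)$, independence gives $E\sum_{\mathbf k}\mu(\mathbf k)\exp(\sum_iU_{I_i})\le2^N$. So, with probability at least $1-(2/e)^N$,
$$\sum_iU_{I_i}\le N-\log\mu(\mathbf k)\qquad\text{for all }\mathbf k.\tag{12}$$

Define $\mu_N$ on sequences with $k_0=k_N=0$ recursively. Given $\mathbf k$, form $\mathbf k'$ with independent choices as follows. Each interior entry $k'_{2i}$ is $2k_i$ plus a fair bit. Each odd entry is $k'_{2i-1}=k_{i-1}+k_i+d_i$, where $P(d_i=d)$ is proportional to $(1+|d|)^{-2}$.

Let $H_N$ be the maximum of $-\log\mu_N(\mathbf k)$ over geodesics. It is finite because geodesics are bounded. For a geodesic, Lemma 4(a) gives $|d_i|\le C\Lambda_{I_i}$. Apply (12) to $\tilde U_I=\Lambda_I/C_1$, where $C_1$ bounds $\|\Lambda_I\|$. Since $2\log(1+C\Lambda_I)\le C+\tilde U_I/2$, the Borel–Cantelli lemma gives
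$$H_{2N}\le H_N+\tfrac12(N+H_N)+CN$$
for all large $N$. Therefore $\limsup H_N/N\le C$. Now apply (12) to $U$. ∎

### 5.2 The difference is bounded

Write $D_\lambda=D((0,0),(\lambda,0))$. On the piece of a path in its cell $I$, we have $|D/\delta-(c_\delta-c'_\delta)|\le6\Lambda_I$. Apply Lemma 6 along a geodesic of each landscape. Almost surely, for all small dyadic $\delta$,
$$|D_\lambda/\lambda-(c_\delta-c'_\delta)|\le C.$$
In particular the deterministic numbers $c_\delta-c'_\delta$ stay bounded. So $|D_\lambda|\le C\lambda$ almost surely, with $C$ independent of $\lambda$. Put
$$\bar a=\sup_\lambda\ \operatorname{ess\,sup}D_\lambda/\lambda,\qquad J=\bar a\Delta-D,\qquad J_\lambda=\bar a\lambda-D_\lambda.$$
By (L2), continuity and splitting along geodesics, almost surely
$$0\le J\le C\Delta\qquad\text{for all pairs}.$$
The function $J$ is superadditive along $L$-geodesics and subadditive along $L'$-geodesics. Let $J^I$ denote $J/\delta$ in the coordinates of the view from $I$.

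### 5.3 The difference vanishes

**Lemma 7.** *$J_\lambda/\lambda\to0$ in probability as $\lambda\to0$.*

*Proof.* Suppose not. Then there are $\theta>0$ and arbitrarily small dyadic $\delta'$ with $P(J_{\delta'}>2\theta\delta')\ge\theta$. We show that geodesics must cross many pieces with large $J$, and that this contradicts the definition of $\bar a$.

*Choice of constants.* Put $p_0=e^{-2C_0}$. Choose a power of two $B\ge4$ with $(1-\theta)^{B-2}\le p_0/3$. We use only the meshes $\delta=B\delta'$. Choose $\Lambda_0$ with $P(\Lambda_I>\Lambda_0)\le p_0/3$.

For $1\le b\le B-2$ write $u=b/B$ and $v=(b+1)/B$. Suppose that
$$\Lambda_I\le\Lambda_0,\qquad J^I((u,0),(v,0))>2\theta/B.\tag{13}$$
By Lemma 4(b) there is a deterministic $\rho\in(0,\frac1{12B})$ such that (13) implies
$$J^I((u,x),(v,y))>\theta/B\qquad\text{for }|x|,|y|\le3\rho.\tag{14}$$

*Forcing geodesics through the piece.* Assume (13), and assume that $I$ is a cell of an $L$-geodesic $\gamma$. Work in the view from $I$. Replace the piece of $\gamma$ over $[0,1]$ by three geodesics, joined at $(u,0)$ and $(v,0)$. This loses at most $M_0=M_0(B,\Lambda_0)$ of action. Put $M=M_0+1$ and
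$$V(t,y)=M\big(\phi_1(t)+\phi_2(t)\big)\chi(y).$$
Here $\phi_1,\phi_2$ are continuous probability densities supported in $[u-\eta,u]$ and $[v,v+\eta]$. The function $\chi$ is smooth, with $1_{[-\rho,\rho]}\le\chi\le1_{[-2\rho,2\rho]}$. By Lemma 4(a), for a small deterministic $\eta$ the modified path collects the full reward $\int V\,dt=2M$.

Let $g=g_{I,b}$ be $\delta^{-1}\partial_yV$, transported to the original coordinates. Then $\int g^2$ does not depend on $\delta$ or $I$. Up to an additive constant, $g[\cdot]$ is $\delta$ times the reward.

By Lemma 4(c), any $L^g$-geodesic does at least as well as the modified path. In the units of the view, its $L$-action is therefore within $M_0$ of optimal, and its reward is at least $2M-M_0>M$. So it meets both boxes
$$[u-\eta,u]\times[-2\rho,2\rho]\qquad\text{and}\qquad[v,v+\eta]\times[-2\rho,2\rho].$$
Its subpath between the two visits is also within $M_0$ of optimal. By Lemma 4(a), this subpath has a Hölder bound independent of $\eta$. Hence, for $\eta$ small enough, it is within $3\rho$ of $0$ at times $u$ and $v$.

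The shift by $g$ changes neither landscape between times $u$ and $v$, so (14) still holds after the shift. It changes $J_\lambda$ by at most $2M\delta$.

*Counting.* Choose $M_1$ with $P(\max_bW(g_{I,b})>M_1)\le p_0/3$. Call $(I,b)$ *good* if (13) holds and $W(g_{I,b})\le M_1$. By (L1), the probability that $I$ has no good $b$ is at most $p_0$. Apply Lemma 6 to $2C_0$ times the indicator of this event. Almost surely, for large $N$, at least half the cells of any $L$-geodesic have a good $b$.

None of the constants chosen so far depends on $\lambda$. Given $\varepsilon>0$, the definition of $\bar a$ provides a $\lambda$ with $P(J_\lambda\le\varepsilon\lambda)>0$. Define two events.

- $\mathcal E_{I,b}$: we have $J_\lambda\le\varepsilon\lambda$, the cell $I$ belongs to some $L$-geodesic, and $(I,b)$ is good.
- $\mathcal F_{I,b}$: we have $J_\lambda\le\varepsilon\lambda+2M\delta$. Moreover, in the view from $I$, every $L$-geodesic is within $3\rho$ of $0$ at times $u,v$, and its piece between these times has $J^I>\theta/B$.

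The shift by $g$ maps $\mathcal E_{I,b}$ into $\mathcal F_{I,b}\cap\{W(g)\le M_1+\int g^2\}$. By (L4), $P(\mathcal E_{I,b})\le C_2P(\mathcal F_{I,b})$, with $C_2$ independent of $\varepsilon$, $\lambda$ and $\delta$.

For given $i$ and $b$, at most one event $\mathcal F_{I,b}$ occurs. Indeed, in units of $\delta$, two cells with the same $i$ differ by an affine function with integer values at $0$ and $1$. If its absolute value is at most $6\rho$ at both $u$ and $v$, it vanishes.

Since $J$ is nonnegative and superadditive along an $L$-geodesic, at most $(B/\theta)(\varepsilon N+2M)$ of the events $\mathcal F_{I,b}$ occur. Summing over $(I,b)$ gives
$$\frac N2\big(P(J_\lambda\le\varepsilon\lambda)-o(1)\big)\le\frac{C_2B}{\theta}(\varepsilon N+2M)\,P(J_\lambda\le\varepsilon\lambda+2M\delta).$$
Divide by $N$ and let $\delta\to0$. We obtain $1/2\le C_2B\varepsilon/\theta$, which is false for small $\varepsilon$. ∎

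Put $S_I=\sup_{x,y\in[0,1]}J^I((0,x),(1,y))$. Then $S_I\le C$. By Lemma 7, (L2) and Lemma 4(b), $S_I\to0$ in probability as $\delta\to0$. So for any $M$ and $\varepsilon$, Lemma 6 applies to $U_I=M1\{S_I>\varepsilon\}$ once $N$ is large. Along an $L'$-geodesic we get
$$J_\lambda\le\delta\sum_iS_{I_i}\le\lambda(\varepsilon+C/M).$$
Hence $J_\lambda=0$. By (L2), continuity and subadditivity, $J=0$ on all pairs. Since $c_1=c_1'=0$, we have $\bar a=0$, and so $L=L'$.

This proves uniqueness and, with Section 4, convergence. Taking the two laws equal shows that $L$ is a function of $W$.

### 5.4 The constant

The landscape $L^{(\delta)}$, with the rescaled noise, satisfies the axioms. So it has the law of $L$, and $c_{\delta\delta'}=c_\delta+c_{\delta'}$. Define $\kappa$ by $c_{1/2}=-\kappa\log2$. By (11),
$$\tau(\ell)^{4/3}-\tau(\ell/2)^{4/3}\longrightarrow\tfrac43\kappa\log2 .$$
Summing over dyadic scales gives $\tau(\ell)^{4/3}/\log\ell\to\frac43\kappa$, and (2) gives $\kappa>0$. This completes the proof of Theorem 2. ∎

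We now identify $\kappa$. Let $P_N$ be the maximum of $W[\gamma]-\frac12\int_0^1\gamma'^2$ over polygons with mesh $1/N$ that vanish at $0$ and $1$. Theorem 1 of [16] gives $P_N=a^*\log N+O_P(1)$ for dyadic $N$. We claim that $\kappa=a^*$.

For such a polygon, $c_{1/N}=-\kappa\log N$ and (1) give
$$\Big|\sum L(\text{pieces})-\Big(W[\gamma]-\tfrac12\int\gamma'^2\Big)+\kappa\log N\Big|\le\frac CN\sum_iU_{I_i}.$$
Here $U_I$ is a small multiple of $\Lambda_I+\sup_{x,y\in[0,1]}|W[(0,x)(1,y)]|$, computed in the view. Applying Lemma 6 to the polygon inscribed in a geodesic gives $P_N\ge\kappa\log N-O_P(1)$.

The maximising polygon has $\int\gamma'^2=O_P(\log N)$, because $\max(W[\gamma]-\frac14\int\gamma'^2)$ has the law of $2^{1/3}P_N$. Apply (12) with a $\mu$ whose increments are independent, with weights proportional to $(1+|d|)^{-2}$. By Jensen's inequality, the maximising polygon has $-\log\mu(\mathbf k)=O_P(N\log\log N)$. Superadditivity of $L$ then gives $P_N\le\kappa\log N+O_P(\log\log N)$. Hence $\kappa=a^*$.

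## 6. The confined line

For a continuous function $k$ on $[-R,R]$ and $b\in\mathbb R$, let $\Gamma_R(k,b)$ maximise
$$A(\gamma)+\int_{-R}^R\big(k\gamma-\tfrac12\gamma^2\big)\,dt\qquad\text{subject to }\gamma(\pm R)=b.$$
A maximiser exists by Lemma 4(a). Write $\Gamma_R=\Gamma_R(0,0)$. **The variable $Z$ of Theorem 1 is the limit in law of $\Gamma_R(0)$ as $R\to\infty$.** Section 7 proves that this limit exists.

**Lemma 8.**

(a) *Let $g<g'$ be continuous. Suppose that $\gamma$ and $\gamma'$ maximise $A+g[\cdot]$ and $A+g'[\cdot]$ on $[-R,R]$, each for its own endpoints. If $\gamma\le\gamma'$ at $\pm R$, then $\gamma\le\gamma'$ everywhere.*

(b) *$\Gamma_R(k,b)$ is almost surely unique.*

(c) *If $\psi\in C^2$ and $\psi(\pm R)=b$, then $\Gamma_R(\psi-\psi'',b)\overset d=\Gamma_R+\psi$.*

*Proof.* (a) Otherwise, exchange the two paths on a maximal interval where $\gamma>\gamma'$. The sum of the two objectives increases by the integral of $g'-g$ over the enclosed region, which is impossible.

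(b) By (L2), the set of maximisers for $(k+\varepsilon,b+\varepsilon)$ has the law of the set for $(k,b)$ raised by $\varepsilon$. By (a), the largest value of a maximiser at a given time is then stochastically at most the smallest value plus $\varepsilon$. Let $\varepsilon\to0$ and use rational times.

(c) Put $k=\psi-\psi''$. Let $\psi_j$ interpolate $\psi$ linearly on uniform partitions with mesh tending to $0$. Apply (L2) on each subinterval and use (L1). It follows that $\Gamma_R(k,b)-\psi_j$ has the law of the maximiser, with zero endpoints, of
$$A(\gamma)-\tfrac12\int\gamma^2\,dt+\int\gamma\,d\mu_j,\qquad\mu_j=d\psi_j'+(k-\psi_j)\,dt .$$
The measures $\mu_j$ have bounded total variation and tend weakly to $0$. By Lemma 4(a), semicontinuity and (b), these maximisers converge to $\Gamma_R$. ∎

In particular, for constants $z$ and $b$,
$$\Gamma_R(z,b)\overset d=\Gamma_R+z+(b-z)\frac{\cosh(\cdot)}{\cosh R}.\tag{15}$$
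The axioms are preserved by the reflection $y\mapsto-y$ combined with a change of sign of $W$. So $\Gamma_R\overset d=-\Gamma_R$, by Theorem 2.

## 7. Proof of Theorem 1

*Step 1: coordinates.* Let $\mathcal W$ be the square centred at $\mathbf x_0$ with side $n^{-1/8}$. Put $n'=n\inf_{\mathcal W}\pi$. Choose $\ell\to\infty$ with
$$\ell^2/\tau(\ell)=\sigma\big(n'/(2a_1a_2)\big)^{1/2},$$
and put $r_n=\sigma/\omega$. Since $\log\ell\sim\frac14\log n$, (5) gives
$$r_n=\Big(\frac{2\sigma^2a_1a_2}{n'}\Big)^{1/4}\tau^{-1/6}\sim\Big(\frac{2\sigma^2a_1a_2}{n\pi(\mathbf x_0)}\Big)^{1/4}\Big(\frac\kappa3\log n\Big)^{-1/8}.\tag{16}$$

For $\mathbf x-\mathbf x_0=(d_1,d_2)$, use the coordinates
$$t=\beta(a_1d_1-a_2d_2)/r_n,\qquad y=(a_1d_1+a_2d_2)/r_n .$$
Intensity $n'$ becomes intensity $\omega^2$. Subgraphs of admissible paths are lower sets, and every lower set generated by finitely many points is such a subgraph. Since $n^{-\alpha/8}/\beta\to0$, we have, uniformly on $\mathcal W$,
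$$\big(f(\mathbf x)-f(\mathbf x_0)\big)/r_n=y+o(1)(|t|+|y|).\tag{17}$$

*Step 2: the level curve.* Fix $z\in\mathbb R$ and put $c_n=f(\mathbf x_0)+zr_n$. Consider those points among $\mathbf x_0,\mathbf X_1,\dots,\mathbf X_n$ at which $\hat f_n\le c_n$. Let $S=\{y\le\gamma_n(t)\}$ be the lower set they generate. We obtain a version of Groeneboom's switching relation [10]:
$$\hat f_n(\mathbf x_0)\le c_n\iff\gamma_n(0)\ge0.\tag{18}$$

The set $S$ maximises $\sum_{\mathbf X_i\in S}(c_n-Y_i)$ over lower sets. Indeed, it clearly maximises $\sum_{\mathbf X_i\in S}(c_n-\hat f_n(\mathbf X_i))$. By the optimality conditions for least squares, the residuals $Y_i-\hat f_n(\mathbf X_i)$ have nonnegative sum on every lower set, and zero sum on $S$.

*Step 3: crude localisation.* Compare $S$ with $S_0=\{f\le c_n\}$. By (4) and Poissonisation,
$$\sum_{\mathbf X_i\in S\triangle S_0}|f(\mathbf X_i)-c_n|\le2\max_{S'\text{ lower}}\Big|\sum_{\mathbf X_i\in S'}\varepsilon_i\Big|=O_P(\sqrt n\log n).$$
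Put $t_n=n^{-1/7}/r_n$. If $\gamma_n(t_n)\ge t_n/2$, then $S$ contains the fixed triangle
$$\{t_n/4\le y\le t_n/2-|t-t_n|/\beta\}.$$
In the original coordinates this triangle has area of order $n^{-2/7}$, and $f-c_n\ge cn^{-1/7}$ on it. The sum above would then be at least $cn^{4/7}$ with probability tending to one. The other three choices of signs are handled in the same way.

So $|\gamma_n(\pm t_n)|\le t_n/2$ with probability tending to one. On this event, $\gamma_n$ and all its admissible modifications over $[-t_n,t_n]$ stay inside $\mathcal W$, because $n^{-1/7}/\beta=o(n^{-1/8})$.

*Step 4: reduction to the Poisson model.* Since $P(\mathbf X_1\in\mathcal W)\to0$, the sample in $\mathcal W$ can be coupled to equal a Poisson process of intensity $n\pi$ with probability tending to one. Split this process into a homogeneous part of intensity $n'$ and an extra part of intensity $O(n^{1-\alpha/8})$. Extend the homogeneous part to the plane. With marks $\xi_i=-\varepsilon_i/\sigma$, it defines $W_\ell$ and $L_\ell$.

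The errors at the extra points are negligible. Two admissible paths with common endpoints over a time interval of bounded length enclose a set of original diameter $O(r_n/\beta)$. This set lies in one of $O(n)$ fixed squares of side $r_n\log n$. In each square, (4) applies to the extra points with $v=n^{1/2-\alpha/9}$. By a union bound, their total mark over any lower set of any of the squares is $o_P(\omega)$.

Put
$$\nu_n=\omega^{-2}\sum_{\mathbf X_i\in\mathcal W}r_n^{-1}\big(c_n-f(\mathbf X_i)\big)\,\delta_{(t_i,y_i)}.$$
Divide the criterion of Step 2 by $\sigma\omega$. We obtain
$$A_\ell(\zeta)+\nu_n[\zeta]\le A_\ell(\gamma_n)+\nu_n[\gamma_n]+o_P(1).\tag{19}$$
This holds uniformly over subintervals of $[-t_n,t_n]$ of bounded length, and over admissible $\zeta$ that agree with $\gamma_n$ at the ends of the subinterval.

By (17) and the law of large numbers, $\nu_n^\pm\to(z-y)^\pm$ vaguely in probability. On a fixed time interval and for large $n$, the atoms with $|y|>|z|+1$ have sign opposite to $y$. So $\sup_\zeta\nu_n[\zeta]=O_P(1)$ there.

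*Step 5: sharp localisation.* We claim that
$$\sup_{|t|\le t_n}\big(|\gamma_n(t)|-|t|\big)=O_P(1).\tag{20}$$
We prove the upper bound on $\gamma_n$; the lower bound is symmetric.

Suppose that $\gamma_n(t)-|t|$ has a positive maximum at $t_0$, and put $h=\gamma_n(t_0)$. Then $|t_0|\le h$ and $\gamma_n(t)\le h+|t-t_0|$. By Step 3, $|t_0|\le t_n-1$ and $h\le n/2$.

Translate the origin to $(i/4,\lfloor h\rfloor)$, with the integer $i$ chosen so that $t_0$ moves into $[\frac14,\frac34]$. Let $\Lambda$ be the corresponding translate of $\Lambda_\ell$. By Proposition 3 and a union bound over all such translates,
$$\Lambda\le\bar\Lambda\log(2+h),\qquad\text{where }\|\bar\Lambda\|\le C.$$
In the new coordinates, $\gamma_n(t_0)\ge0$ and $\gamma_n<2$ on $[0,1]$.

Let $\zeta$ consist of geodesics from $(0,2)$ to $(t_0,-3)$ and from there to $(1,2)$. Then $A_\ell(\zeta)\ge-C\Lambda$ and $\sup|\zeta|\le C\Lambda$. Form $\zeta'$ by following $\gamma_n$ instead of $\zeta$ on the maximal interval around $t_0$ where $\gamma_n>\zeta$. Let $\Omega$ be the region between $\zeta$ and $\zeta'$.

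Suppose that $h\ge C_3\Lambda$, with $C_3$ large. By (17), every atom of $\nu_n$ in $\Omega$ is at most $-h/(4\omega^2)$. Let $\#\Omega$ be the number of these atoms. Since $A_\ell(\zeta')\le5\Lambda$, (19) gives
$$C\Lambda\ge A_\ell(\zeta')-A_\ell(\zeta)\ge\frac{h}{4\omega^2}\,\#\Omega-1 .\tag{21}$$
In particular $A_\ell(\zeta')\ge-C\Lambda$. By Lemma 4(a), both $\zeta$ and $\zeta'$ have Hölder constant at most $C\Lambda$. So $\Omega$ contains the rectangle $[t_0,t_0+c\Lambda^{-2}]\times[-2,-1]$.

With probability tending to one, $\Lambda\le\log^2n$. By Chernoff's inequality on a fine grid, also with probability tending to one, every rectangle in $[-n,n]^2$ of height 1 and width at least $n^{-1/10}$ contains at least half its expected number of homogeneous points. Then (21) gives $h\le C\Lambda^3$. This bound also holds if $h<C_3\Lambda$.

Thus $h\le C\bar\Lambda^3\log^3(2+h)$, so $h=O_P(1)$. This proves (20).

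*Step 6: the limit.* By (19), (20) and Lemma 4(a), the paths $\gamma_n$ are tight for locally uniform convergence. Take a subsequential limit $(W,L,\gamma)$, realised as in Section 4. By Lemma 5, on each $[-R,R]$ the path $\gamma$ maximises $A(\gamma)+\int(z\gamma-\frac12\gamma^2)$ for its own endpoints.

By (20), the event $\{|\gamma(\pm R)|\le2R\}$ has probability tending to one as $R\to\infty$. On this event, Lemma 8(a) gives, for each $\varepsilon>0$,
$$\Gamma_R(z-\varepsilon,-2R)\le\gamma\le\Gamma_R(z+\varepsilon,2R).\tag{22}$$
By (15), the two bounds at time $0$ have the laws of $\Gamma_R(0)+z\mp\varepsilon+O(R/\cosh R)$. Let $R\to\infty$ and then $\varepsilon\to0$. We find that $\Gamma_R(0)+z$ converges in law to $\gamma(0)$.

So $Z$ exists, and it is symmetric. By Theorem 2, its law depends neither on the subsequence nor on the regression model. Therefore $\gamma_n(0)\xrightarrow{d}Z+z$ along the full sequence.

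*Step 7: the density.* By (15) and (22), $\sup_{[-1,1]}|\Gamma_R|$ is tight as $R\to\infty$. Fix $s\in\mathbb R$, and choose $\psi\in C_c^2(-1,1)$ with $\psi(0)=s$. Put $k=\psi-\psi''$ and $g(t,y)=k(t)\chi(y)$, where $\chi\in C_c(\mathbb R)$ takes values in $[0,1]$ and equals 1 on $[-M,M]$.

Let $\tilde\Gamma$ be $\Gamma_R$ computed in the landscape $L^g$, and put $b=1+\sup|k|$. By Lemmas 4(c) and 8(a), both $\tilde\Gamma$ and $\Gamma_R(k,0)$ lie between $\Gamma_R(-b,-b)$ and $\Gamma_R(b,b)$. If both stay in $[-M,M]$ during $[-1,1]$, then each maximises the other's objective, so they coincide. For large $R$ this fails with probability at most $\varepsilon_M$, where $\varepsilon_M\to0$ as $M\to\infty$.

Now apply Lemma 8(c), (L4) and Cauchy–Schwarz, and let $R\to\infty$. For every continuous $H:\mathbb R\to[0,1]$,
$$EH(Z+s)\le\varepsilon_M+e^{\int g^2/2}\,\big(EH(Z)\big)^{1/2}.$$
So the law of $Z+s$ is absolutely continuous with respect to that of $Z$, for every $s$. A probability measure on $\mathbb R$ with this property is equivalent to Lebesgue measure.

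Finally, (18) and the symmetry of $Z$ give, for every $z$,
$$P\big(\hat f_n(\mathbf x_0)-f(\mathbf x_0)\le zr_n\big)=P(\gamma_n(0)\ge0)\longrightarrow P(Z+z\ge0)=P(Z\le z).$$
Together with (16), this proves Theorem 1. ∎
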